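# On TR and the de Rham-Witt complex of log regular rings

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
1. The motivic filtration of $\mathrm{TR}^n$
2. Log regular rings and the root construction
3. The de Rham-Witt complex and the groups $H^j_n(j)$
4. The pro-system $\mathrm{TR}^\cdot_*(A,P;p,\mathbb Z/p^v)$
5. Descent from the generic fiber

References

## Introduction

In this paper we express topological restriction homology with finite coefficients of a log regular ring of mixed characteristic in terms of its de Rham-Witt complex with log poles. The prime $p$ is arbitrary.

Let $A$ be a noetherian $\mathbb Z_{(p)}$-algebra. Let $P$ be a finitely generated saturated monoid whose group completion $L$ is torsion free, and let $\alpha\colon P\to(A,\cdot)$ be a map of monoids. We assume:

**(H)** The log ring $(A,P)$ is log regular in the sense of Kato [17], and $\alpha(h)\in pA$ for some $h\in P$.

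The second condition says that $p$ is invertible where the log structure is trivial. Examples are all discrete valuation rings of mixed characteristic and, locally, all semistable or log smooth schemes over them. There is no assumption on residue fields and no assumption of excellence. We write $\mathrm{TR}^n(A,P;p)$ for the $C_{p^{n-1}}$-fixed points of Rognes' log topological Hochschild spectrum [23], and $W_\cdot\,\omega^*_{(A,P)}$ for the de Rham-Witt complex with log poles.

**Theorem A.** *Suppose that $(A,P)$ satisfies (H) and that $A$ is an algebra over $\mathbb Z[\mu_{p^v}]$. Then, for all $q$, the canonical map*
$$\bigoplus_{j+2s=q}W_\cdot\,\omega^j_{(A,P)}\otimes\mu_{p^v}^{\otimes s}\longrightarrow \mathrm{TR}^\cdot_q(A,P;p,\mathbb Z/p^v)$$
*is a pro-isomorphism.*

For $p$ odd and $A$ a complete discrete valuation ring with perfect residue field, this is the main theorem of Hesselholt and Madsen [15, Th. C]; their spectrum is compared with ours in Section 4.3. They later extended it to smooth algebras over such rings, again for $p$ odd [16]. For $F$-finite excellent regular rings, Mathew [21] deduced from the Beilinson-Lichtenbaum conjecture that the limit $\mathrm{TR}(A;p,\mathbb Z/p)$ is $K(1)$-local in high degrees. Andriopoulos [2] has studied the case of smooth schemes over $\mathcal O_{\mathbb C_p}$. To our knowledge, Theorem A is new for semistable reduction, and for $p=2$ it is new already for valuation rings.

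The motivic filtration gives a spectral sequence
$$H^j_n(i;\mathbb Z/p^v)\Rightarrow \mathrm{TR}^n_{2i-j}(A,P;p,\mathbb Z/p^v),\qquad 0\le j\le i,$$
and Theorem A is a consequence of two facts about its terms. Neither requires roots of unity. Choose linear forms $\ell_m\colon L\to\mathbb Z$ such that $P=\{k\mid \ell_m(k)\ge0\text{ for all }m\}$, and put $e=\max_m\ell_m(h)$. For a discrete valuation ring one can take $e$ to be the absolute ramification index.

**Theorem B.** *Suppose that $(A,P)$ satisfies (H).*

(i) *For all $n$, $j$ and $v$, the canonical map $W_n\,\omega^j_{(A,P)}/p^v\to H^j_n(j;\mathbb Z/p^v)$ is an isomorphism.*

(ii) *Let $p^N>2e$ and $j\le i$. Then the kernel and cokernel of*
$$v_1\colon H^j_\cdot(i;\mathbb Z/p)\to H^j_\cdot(i+p-1;\mathbb Z/p)$$
*are annihilated by the $N$-fold restriction map $R^N$.*

Without roots of unity, the remaining terms are given by descent. For $S$ perfectoid, let $\mathcal T_n(i)(S)=\mathrm{TR}^n_{2i}(S;p,\mathbb Z_p)$. This is an invertible $W_n(S)$-module.

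**Theorem C.** *Suppose that $(A,P)$ satisfies (H) and that $\alpha(P)\subset A[1/p]^\times$. For $i\ge1$ and $j\le i$, there is a natural pro-isomorphism*
$$H^j_\cdot(i;\mathbb Z/p^v)\cong H^j_{\rm arc}(A,\mathcal T_\cdot(i)/p^v).$$
*In particular, $W_\cdot\,\omega^j_{(A,P)}/p^v\cong H^j_{\rm arc}(A,\mathcal T_\cdot(j)/p^v)$ for $j\ge1$. If $A$ is a complete discrete valuation ring with quotient field $K$, and $C$ is a completed algebraic closure of $K$, then the right-hand side is pro-isomorphic to $H^j(G_K,\mathcal T_\cdot(i)(\mathcal O_C)/p^v)$.*

From this we obtain Hesselholt's conjecture on Galois descent [13, Conj. 5.1], which he stated for $p$ odd. Mathew [21] proved a descent theorem for the limit spectrum, for $p$ odd, and observed that the conjecture is stronger.

**Theorem D.** *Let $K$ be a complete discrete valuation field of characteristic zero with perfect residue field of characteristic $p>0$. For all $q>0$, the canonical map*
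$$\mathrm{TR}^\cdot_q(\mathcal O_K|K;p,\mathbb Q_p/\mathbb Z_p)\to \mathrm{TR}^\cdot_q(\mathcal O_{\bar K}|\bar K;p,\mathbb Q_p/\mathbb Z_p)^{G_K}$$
*is a pro-isomorphism, and $H^m(G_K,\mathrm{TR}^n_q(\mathcal O_{\bar K}|\bar K;p,\mathbb Q_p/\mathbb Z_p))=0$ for all $m,n\ge1$.*

We do not evaluate any Tate spectral sequence. Instead, we realize the log theory as the degree zero part of the ordinary theory of a graded ring $\tilde A$, in which $p$ divides an element with all $p$-power roots. The ring $\tilde A$ presents the $p$-power root stack of $(A,P)$; the use of root stacks in this subject is due to Binda, Lundemo, Merici and Park [8] and to Diao and Yao [10].

The Segal conjecture for $\tilde A$ implies that, at high levels, the cone of $v_1$ is annihilated by very small roots. At a fixed level, on the other hand, such roots act injectively on the degree zero part. This proves Theorem B(ii). The idea of combining $v_1$ with the Segal conjecture comes from the work of Bhatt and Mathew [5] on syntomic cohomology. Their theorem on regular rings is our main input.

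The second condition in (H) cannot be dropped. For a discrete valuation ring with the trivial log structure, the product of the Bott element and $d\log\pi$ is not in the image of the map in Theorem A. The theorem also fails for the non-noetherian ring $\mathcal O_{\bar K}$ [13, §5]. Except for Theorem B(i), we do not determine the groups at a fixed level $n$.

All rings are commutative $\mathbb Z_{(p)}$-algebras. Spectra and complexes are $p$-completed unless we say otherwise, $X/p^v$ denotes a mapping cone when $X$ is a spectrum or a complex, and we drop $p$ from the notation $\mathrm{TR}^n(-;p)$.

## 1. The motivic filtration of $\mathrm{TR}^n$

**1.1.** Let $\mathcal Q$ be the category of $p$-torsion free rings $B$ such that $L_B\otimes^{\mathbb L}_BB/p$ has Tor-amplitude in $[-1,0]$. The quasiregular semiperfectoid rings $S$ form a basis for the quasisyntomic topology on $\mathcal Q$ [6, §4].

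For such $S$, let $T=\mathrm{THH}(S)$ and $\Delta=\pi_0T^{t\mathbb T}$. This is the Nygaard completed prism of $S$ [7, §13]. It comes with a Frobenius $\varphi$, an ideal $I$, twists $\Delta\{i\}$, and a filtration $\mathcal N^{\ge m}$ with $p$-torsion free quotients $\mathcal N^m$. The line bundle $\Delta\{1\}/\mathcal N^{\ge1}$ is canonically trivial.

Put $I_s=I\varphi(I)\cdots\varphi^{s-1}(I)$. The spectra $T$, $T^{hC_{p^s}}$ and $T^{tC_{p^s}}$ are even, and
$$\pi_{2i}T^{hC_{p^s}}=\mathcal N^{\ge i}\{i\}/I_s\mathcal N^{\ge i+1}\{i\},\qquad \pi_{2i}T^{tC_{p^s}}=\Delta\{i\}/I_s. \tag{1.1.1}$$
Indeed, these are the quotients of $\pi_*T^{h\mathbb T}$ and $\pi_*T^{t\mathbb T}$ by the series $[p^s](t)$ of an orientation $t$. This series generates $tI_s$, since both $[p](t)$ and $\varphi(t)$ generate $tI$ [6, §6]. We evaluate all these sheaves on $B\in\mathcal Q$ by taking derived sections.

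We use the syntomic class $v_1\in H^0(\mathbb Z_p,\Delta\{p-1\}/p)$ of [5, §2.2]. It is a nonzero divisor that generates $I\Delta\{p-1\}/p$. It lifts to a class $\tilde\theta$ in $\mathcal N^{\ge p}\{p-1\}/p$, whose image $\theta\in\mathcal N^p/p$ is carried by $\varphi$ to a unit. Over $\mathbb Z[\mu_p]$, it is the $(p-1)$st power of the Bott element. Note that $I_n\equiv I^{(p^n-1)/(p-1)}$ modulo $p$.

Filtering the fiber sequence of [4, Rem. 5.5.8] by the conjugate filtration gives a natural finite filtration of $\mathcal N^a(B)$ by $B$-modules with graded pieces
$$\textstyle\bigwedge^aL_B[-a]\quad\text{and}\quad(\bigwedge^{a-b}L_B/b)[b-a-1],\quad 2\le b\le a. \tag{1.1.2}$$
The first of these is a quotient, induced by $\mathrm{THH}\to\mathrm{HH}$. Hence $\mathcal N^a(B)/p^v$ lies in $D^{[0,a]}$, and its $H^a$ is $\Omega^a_B/p^v$.

**1.2.** By [22, Th. II.4.10],
$$\mathrm{TR}^n(S)=\operatorname{fib}\Big(\prod_{0\le s<n}T^{hC_{p^s}}\to\prod_{0<s<n}T^{tC_{p^s}}\Big). \tag{1.2.1}$$
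We define $\mathrm{Fil}^i\mathrm{TR}^n(S)$ by applying $\tau_{\ge2i}$ to each factor. Equivalently, it is $\tau_{\ge2i-1}\mathrm{TR}^n(S)$. By descent we get a complete multiplicative filtration of $\mathrm{TR}^n(B)$ for $B\in\mathcal Q$; compare [1]. We put
$$\mathcal W_n(i)(B)=\mathrm{gr}^i\mathrm{TR}^n(B)[-2i].$$
Syntomic classes, such as $v_1$, give classes in the cohomology of these complexes that are compatible with $R$.

Formula (1.2.1) is obtained by taking fixed points in a presentation of $T$ as an iterated pullback of genuine ring $\mathbb T$-spectra whose $C_{p^s}$-fixed points are even. The product, the operators $F$, $V$, $d$ and the Hopf map $\eta$ are therefore defined term by term. So are the homotopies that prove the relations among them [12, §1]. The map $R$ is a projection.

If $X$ is even and $Z$ is $(2i+a)$-connective with $0\le a\le2$, then $\operatorname{Map}(Z,\tau_{\ge2i+2a}X)\to\operatorname{Map}(Z,X)$ is an inclusion of components. It is an equivalence if $a\le1$. It follows that $R$, $F$ and $V$ preserve the filtration, that $d$ and $\eta$ lift to maps $\Sigma\mathrm{Fil}^i\to\mathrm{Fil}^{i+1}$, and that the relations hold for these lifts.

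**Lemma 1.2.2.** (i) *The complex $\mathcal W_n(i)(B)$ is naturally a finite extension of shifts of the complexes $\bigwedge^bL_B$. On each of these, $W_n(B)$ acts through a ghost component $w_s$ with $s<n$.*

(ii) *The complex $\mathcal W_n(i)(B)/p^v$ lies in $D^{[0,i]}$, and the sequence*
$$(\Omega^i_B\oplus\Omega^{i-1}_B)/p^v\xrightarrow{V^{n-1}+dV^{n-1}}H^i(\mathcal W_n(i)/p^v)\xrightarrow{R}H^i(\mathcal W_{n-1}(i)/p^v)\to0$$
*is exact.*

*Proof.* We work on $S$. The functors $\tau_{\ge2i-1}$ preserve a cofibration sequence if its boundary map vanishes on homotopy groups of odd degree. This holds for
$$T_{hC_{p^s}}\to\mathrm{TR}^{s+1}\to\mathrm{TR}^s,$$
because the boundary map factors through $T^{tC_{p^s}}$.

Next, let $X_m\subset T_{hC_{p^s}}$ be the skeleton filtration, with $X_m/X_{m-1}=\Sigma^mT$. Since $\pi_*T$ is even and $p$-torsion free, $\pi_*T\to\pi_{\rm even}X_{m-1}$ is onto for $m$ odd. The map $\pi_*T\to\pi_*T_{hC_{p^s}}$ is injective, since its composite with the transfer is $p^s$. So the boundary maps of this filtration also vanish in odd degrees.

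In weight $i$, the quotients with $m=2a$ and $m=2a+1$ therefore contribute $\mathcal N^{i-a}$ and $\mathcal N^{i-a-1}[-1]$. Witt vectors act on them through $F^s$. Now (i) follows from (1.1.2). Both contributions lie in $D^{\le i-a}$, and $X_1=T\oplus\Sigma T$ maps to $\mathrm{TR}^{s+1}$ by $V^s+dV^s$. This proves (ii). ∎

In particular, $\mathrm{Fil}^i\mathrm{TR}^n(B)$ is $i$-connective, with $\pi_i=H^i(\mathcal W_n(i))$, and $\mathrm{Fil}^1=\tau_{\ge1}$.

**1.3.** We say that $B\in\mathcal Q$ satisfies the *Segal condition* if, for all $a\ge0$, the cone of
$$\varphi\colon\mathcal N^a(B)/p\to(\Delta\{a\}/(p,I))(B)$$
lies in $D^{\ge a+1}$. The target is the cone of $v_1$. Using $\tilde\theta$, we see that it has a complete filtration with graded pieces
$$\operatorname{cone}(\theta\colon\mathcal N^{m-p}/p\to\mathcal N^m/p),\qquad m\ge0. \tag{1.3.1}$$

**Lemma 1.3.2.** *Filtered colimits of $p$-torsion free regular rings satisfy the Segal condition.*

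*Proof.* By [5, Th. 4.15], regular rings are $F$-smooth. This means that the Nygaard filtration is complete and that the fiber of the integral map $\varphi$ in weight $a$ has $p$-complete Tor-amplitude in degrees $\ge a+2$. This implies the Segal condition.

Since $\varphi(\theta)$ is a unit, the Segal condition forces the $m$th complex (1.3.1) to lie in $D^{\ge m-p}$. So a bounded number of these complexes contribute to a given degree, and they commute with filtered colimits. ∎

**Lemma 1.3.3.** *Suppose that $B$ satisfies the Segal condition.*

(i) *For $m\ge0$ and $i\in\mathbb Z$, the $p$th power map $\mathcal N^{\ge m}\{i\}/p\to I^m\Delta\{pi\}/p$, evaluated on $B$, has cone in $D^{\ge m+1}$.*

(ii) *For $i\ge0$, the map $\hat\Gamma\colon\mathcal W_n(i)/p\to\Delta\{i\}/(p,I_n)$ induced by $\mathrm{TR}^n\to T^{tC_{p^n}}$, evaluated on $B$, has cone in $D^{\ge i+1}$.*

*Proof.* For (i), use the Nygaard and $I$-adic filtrations, which are complete. As $\Delta\{1\}/\mathcal N^{\ge1}$ is trivial, the maps of graded pieces are the maps in the Segal condition with $a\ge m$.

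Part (ii) is a graded form of the theorem of Tsalidis [27]. The map is the composite
$$\mathrm{TR}^n\to T^{hC_{p^{n-1}}}\xrightarrow{\varphi}T^{tC_{p^n}}.$$
The first map is a base change of $\hat\Gamma$ at level $n-1$. Modulo $p$ we have $I\cong\Delta\{1-p\}$, and the Frobenius of a line bundle is its $p$th power map. So by (1.1.1), the second map is the map of cokernels induced by two maps as in (i), with $m=i+1$ and $m=i$. Its cone lies in $D^{\ge i+1}$, and (ii) follows by induction on $n$. ∎

Let $Q_n(i)(B)$ be the cone of $v_1\colon\mathcal W_n(i)(B)/p\to\mathcal W_n(i+p-1)(B)/p$.

**Proposition 1.3.4.** *Suppose that $B$ satisfies the Segal condition, and let $g\in B$ satisfy $g^{p^{n-1}}\in pB$. Then the Teichmüller element $[g]^2$ annihilates $H^j(Q_n(i)(B))$ for $j\le i$.*

*Proof.* Let $\hat Q$ be the cone of $v_1\colon\Delta\{i\}/(p,I_n)\to\Delta\{i+p-1\}/(p,I_n)$. By Lemma 1.3.3, the cone of $Q_n(i)(B)\to\hat Q(B)$ lies in $D^{\ge i}$. So this map is injective on $H^j$ for $j\le i$.

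The projection $\Delta/I_n\to\Delta/I$ corresponds to $F^{n-1}$, and $F^{n-1}[g]=g^{p^{n-1}}$. Hence $\hat\Gamma([g])$ lies in the ideal $(p,I)$. The complex $\hat Q$ has two cohomology sheaves, and this ideal annihilates both. Therefore $[g]^2$ annihilates $H^*(\hat Q(B))$. ∎

**Lemma 1.3.5.** *Let $\mathcal O$ be a discrete valuation ring of mixed characteristic with perfect residue field. Then $\mathcal W_n(i)(\mathcal O)/p^v$ lies in $D^{[0,1]}$. For $q>0$, the group $\mathrm{TR}^n_q(\mathcal O)$ is torsion of bounded exponent, and it is zero if $q$ is even.*

*Proof.* For $q>0$, the group $\mathrm{THH}_q(\mathcal O)$ is bounded torsion, and it is zero if $q$ is even [19], [18]. The cofibration sequences in the proof of Lemma 1.2.2 show that $\mathrm{TR}^n_q(\mathcal O)$ is bounded torsion.

For $b\ge1$, the complex $\bigwedge^bL_{\mathcal O}[-b]$ is concentrated in degree $1$. So $\mathcal N^a(\mathcal O)\in D^{[0,2]}$, and the motivic spectral sequence for $\mathrm{THH}$ collapses. The vanishing of the even groups then gives $\mathcal N^a(\mathcal O)\in D^{\le1}$. Hence $\Delta\{i\}/p$, and with it $\Delta\{i\}/(p,I_n)$, has no cohomology above degree $1$.

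The first statement now follows from Lemmas 1.3.3(ii) and 1.2.2(ii). Finally, $\mathrm{TR}^n_{2i}(\mathcal O)=H^0(\mathcal W_n(i))$ is torsion free, so it vanishes for $i>0$. ∎

## 2. Log regular rings and the root construction

**2.1.** Let $P_\infty=P[1/p]$ and $G=L[1/p]$. Put $\tilde P=P_\infty\oplus L$, and write its elements as monomials $x^ay^k$. For a $\mathbb Z[P]$-algebra $A$, define
$$\tilde A=A\otimes_{\mathbb Z[P]}\mathbb Z[\tilde P],\qquad P\ni k\mapsto x^ky^k.$$
Thus $\alpha(k)$ is the product of a unit $y^k$ and an element $x^k$ with compatible $p$-power roots.

We grade $\tilde A$ by $G$, giving $x^ay^k$ degree $a-k$. The part of degree $g$ is $A\otimes_{\mathbb Z[P]}\mathbb Z[J_g]$, where $J_g=\{k\in L\mid k+g\in P_\infty\}$. Since the forms $\ell_m$ take integer values on $L$,
$$J_\epsilon=P\quad\text{whenever }0\le\ell_m(\epsilon)<1\text{ for all }m. \tag{2.1.1}$$
In particular, $\tilde A_0=A$.

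**Proposition 2.1.2.** *If $(A,P)$ satisfies (H), then $\tilde A=A\otimes^{\mathbb L}_{\mathbb Z[P]}\mathbb Z[\tilde P]$. This ring lies in $\mathcal Q$ and satisfies the Segal condition.*

*Proof.* By [17, Th. 6.1], $A$ is Tor-independent of $\mathbb Z[P]/\mathbb Z[J]$ for every ideal $J\subset P$. Every $P$-stable subset $J\subset L$ is a filtered union of translates of ideals. Hence $A$ is Tor-independent of $\mathbb Z[J]$, and $A\otimes_{\mathbb Z[P]}\mathbb Z[J]$ embeds in $A\otimes_{\mathbb Z[P]}\mathbb Z[L]$, where $p$ is invertible. This proves the first assertion and shows that $\tilde A$ is $p$-torsion free.

Let $\mathfrak p$ be a prime of $A$, let $J=\alpha^{-1}(\mathfrak p)$, and let $P'=P\setminus J$. By Tor-independence, $L_{A/\mathbb Z[P]}\otimes k(\mathfrak p)$ can be computed from the map $\mathbb Z[P'^{\rm gp}]\to A_{\mathfrak p}/JA_{\mathfrak p}$. Both rings are regular, so this complex lies in degrees $[-1,0]$. As $A$ is noetherian, $L_{A/\mathbb Z[P]}$ has Tor-amplitude in $[-1,0]$. Since $L_{\mathbb Z[\tilde P]}/p$ is a free module, $\tilde A\in\mathcal Q$.

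Choose a regular subdivision $\Sigma$ of the cone dual to $P$, and let $P_\sigma=\sigma^\vee\cap L$ for $\sigma\in\Sigma$. Then $\mathbb Z[P]$ is the finite homotopy limit of the rings $\mathbb Z[P_\sigma]$ [11, §3.5]. We pass to the colimit along multiplication by $p$ and use Tor-independence. This gives
$$\tilde A=\operatorname*{holim}_{\sigma}\tilde A_\sigma,\qquad \tilde A_\sigma=\operatorname*{colim}_rA\otimes_{\mathbb Z[P]}\mathbb Z[p^{-r}P_\sigma\oplus L].$$

The map $L\to p^{-r}L\oplus L$ is injective with torsion free cokernel. So the rings in the colimit are log smooth over $(A,P)$, and hence log regular [17, Th. 8.2]. Their monoids are free modulo units, so the rings are regular. They are $p$-torsion free as above. By Lemma 1.3.2, each $\tilde A_\sigma$ satisfies the Segal condition.

The map $\mathbb F_p[P_\infty]\to\mathbb F_p[P_\sigma[1/p]]$ is a map of perfect rings. Hence $\bigwedge^bL_{\tilde A_\sigma}/p$ is the base change of $\bigwedge^bL_{\tilde A}/p$, and the functor $\bigwedge^bL/p$ preserves the homotopy limit above. By (1.1.2) and (1.3.1), so do the source and target of the map in the Segal condition. Homotopy limits preserve $D^{\ge a+1}$, and the proposition follows. ∎

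**2.2.** Let $B\in\mathcal Q$, and write the elements of $G$ in the group ring $B[G]$ as $z^g$. We have $L_{\mathbb Z[G]}/p=0$, and multiplication by $p$ is bijective on $G$. So Lemma 1.2.2(i) gives
$$H^j(\mathcal W_n(i)(B[G])/p^v)=\bigoplus_{g\in G}H^j(\mathcal W_n(i)(B)/p^v)\cdot[z^g].$$
The same holds for the cohomology of $Q_n(i)$ and for the homotopy groups of $\mathrm{Fil}^i\mathrm{TR}^n/p^v$.

The coaction $\tilde A\to\tilde A[G]$ therefore makes all these groups $G$-graded when $B=\tilde A$. The operator $R$ preserves degrees, $F$ multiplies them by $p$, and $[x^a]$ has degree $a$. We define
$$H^j_n(i;\mathbb Z/p^v)=H^j(\mathcal W_n(i)(\tilde A)/p^v)_0 .$$

Recall that
$$\mathrm{THH}(A,P)=\mathrm{THH}(A)\otimes_{\mathbb S[B^{\rm cy}P]}\mathbb S[B^{\rm rep}P],$$
where $B^{\rm rep}P\subset B^{\rm cy}L$ is the union of the components indexed by $P$.

**Proposition 2.2.1.** *Assume (H). The degree zero part of $\mathrm{THH}(\tilde A)$ is equivalent to $\mathrm{THH}(A,P)$ as a cyclotomic $\mathrm{THH}(A)$-algebra. Hence*
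$$\mathrm{TR}^n_*(A,P;\mathbb Z/p^v)=\mathrm{TR}^n_*(\tilde A;\mathbb Z/p^v)_0.$$

*Proof.* By Proposition 2.1.2, $\mathrm{THH}(\tilde A)$ is the base change of $\mathrm{THH}(A)$ along $B^{\rm cy}P\to B^{\rm cy}P_\infty\times B^{\rm cy}L$. The components of degree zero are indexed by the pairs $(k,k)$ with $k\in P$. Projection to the second factor maps their union to $B^{\rm rep}P$.

This projection is a $p$-adic equivalence. Indeed, $\mathbb F_p[P_\infty]$ is perfect, so each component of $B^{\rm cy}P_\infty$ has the mod $p$ homology of a point. The cyclotomic Frobenius multiplies degrees by $p$, so the components of nonzero degree form a complementary cyclotomic summand. ∎

The spectral sequence of the introduction is the degree zero part of the motivic spectral sequence of $\tilde A$.

**Lemma 2.2.2.** *Assume (H), and let $\epsilon\in P_\infty$ satisfy $p^{n-1}\ell_m(\epsilon)<1$ for all $m$. Then multiplication by $[x^\epsilon]$ is an isomorphism*
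$$H^j(Q_n(i)(\tilde A))_0\to H^j(Q_n(i)(\tilde A))_\epsilon .$$

*Proof.* By Lemma 1.2.2(i) and the five lemma, it is enough to show that
$$\textstyle x^{p^s\epsilon}\colon(\bigwedge^bL_{\tilde A}/p)_0\to(\bigwedge^bL_{\tilde A}/p)_{p^s\epsilon}$$
is an equivalence for $s<n$.

Choose a simplicial resolution $A_\bullet\to A$ by polynomial $\mathbb Z_{(p)}[P]$-algebras. By Tor-independence, $\tilde A_\bullet$ resolves $\tilde A$. In each simplicial degree, $\bigwedge^bL/p$ is a free $\tilde A_\bullet/p$-module. It has a basis consisting of products of the forms $dX$, for $X$ a polynomial variable, and the forms $d\log y^k$. These have degree zero, so the claim follows from (2.1.1). ∎

## 3. The de Rham-Witt complex and the groups $H^j_n(j)$

**3.1.** We recall the definition of a Witt complex over $B$ from [16] and, for $p=2$, from [9]. It is a tower $E^*_n$ of graded-commutative rings with ring maps $W_n(B)\to E^0_n$, a derivation $d$, a ring map $F$ and an additive map $V$. All of these commute with $R$, and $F$ and $V$ extend the operators on Witt vectors. With $\eta=[-1]^{-1}d[-1]$, one requires
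$$xV(y)=V(F(x)y),\quad FV=p,\quad FdV=d+\eta,$$
$$dd=\eta d,\quad d(\eta)=0,\quad Fd[a]=[a]^{p-1}d[a].$$
We have $2\eta=0$, so $\eta=0$ for $p$ odd. The relations imply $dF=pFd$ and $Vd=pdV$. The groups $\mathrm{TR}^\cdot_*(B)$ form a Witt complex in which $\eta$ is the Hopf class [12], [9].

A *log Witt complex* over $(A,P)$ is a Witt complex over $A$ with homomorphisms $d\log\colon L\to E^1_n$ that are compatible with $R$ and $F$ and satisfy
$$d[\alpha(k)]=[\alpha(k)]\,d\log k\quad(k\in P),\qquad d(d\log k)=0,\qquad(d\log k)^2=\eta\,d\log k.$$
The initial one is $W_\cdot\,\omega^*_{(A,P)}$. For $p$ odd, this agrees with the definition in [15]. For $P=0$ we write $W_\cdot\Omega^*_A$.

If $u$ is a unit, then $\lambda=[u]^{-1}d[u]$ satisfies the last two relations in any Witt complex. Indeed, $d\lambda=\eta\lambda-\lambda^2$ is annihilated by $2$, and $d\lambda=dF\lambda=pFd\lambda$. It follows that $W_\cdot\,\omega^*$ does not change if we adjoin units to $P$.

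By Section 1.2, the groups $\pi_j\mathrm{Fil}^j\mathrm{TR}^n(\tilde A)$ form a Witt complex over $\tilde A$ whenever $\tilde A\in\mathcal Q$. The relation for $Fd[a]$ holds because $\mathrm{Fil}^1=\tau_{\ge1}$.

The classes $c_r=[x^{k-k/p^r}]\,d[x^{k/p^r}]$ satisfy $c_r=pc_{r+1}$ in a derived $p$-complete group. Hence $d[x^k]=c_0=0$. So $d\log k=[y^k]^{-1}d[y^k]$ defines a log Witt complex over $(A,P)$, and we obtain the canonical maps
$$W_n\,\omega^j_{(A,P)}\to\pi_j\mathrm{Fil}^j\mathrm{TR}^n(\tilde A)\to H^j(\mathcal W_n(j)(\tilde A)/p^v).$$
The composite has image in degree zero.

**3.2.** We first treat monoid algebras. In this section $\mathrm{TR}^n$ is not completed. We use the following result [16, Th. C], [14, §2]. For every ring $B$, each element of $\mathrm{TR}^n_*(B[X^{\pm1}])$ is uniquely a finite sum
$$\sum_c\big(a_c[X]^c+b_c[X]^cd\log X\big)+\sum_{0<u<n,\ p\nmid c}\big(V^u(a_{u,c}[X]^c)+dV^u(b_{u,c}[X]^c)\big) \tag{3.2.1}$$
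with $a_c,b_c\in\mathrm{TR}^n_*(B)$ and $a_{u,c},b_{u,c}\in\mathrm{TR}^{n-u}_*(B)$.

**Lemma 3.2.2.** *If $D$ is a polynomial algebra over $\mathbb Z_{(p)}$, then the map*
$$W_n\,\omega^*_{(D[P],P)}/p^v\to\mathrm{TR}^n_*(D[L])/p^v$$
*is injective.*

*Proof.* Suppose first that $P=0$. By [16, §1] and [9, §4], the group $W_n\Omega^j_{\mathbb Z_{(p)}}$ vanishes for $j\ge2$, and for $j=1$ it is $\bigoplus_{0<s<n}\mathbb Z/p^s\cdot dV^s(1)$. We have $\mathrm{THH}_1(\mathbb Z_{(p)})=0$ and, by Lemma 1.3.5, $\mathrm{TR}^n_2(\mathbb Z_{(p)})=0$. The sequences $T_{hC_{p^s}}\to\mathrm{TR}^{s+1}\to\mathrm{TR}^s$ then show that $\mathrm{TR}^n_1(\mathbb Z_{(p)})$ has the same generators and the same order. This settles the case $D=\mathbb Z_{(p)}$.

By [16, Th. B] and [9, §4], every element of $W_n\Omega^*_{B[X]}$ is a sum of the form (3.2.1), with coefficients in $W_\cdot\Omega^*_B$, with $c\ge0$, and with $b_0=0$. The uniqueness in (3.2.1) now gives the case $P=0$ by induction on the number of variables.

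For general $P$, let $E=W_\cdot\,\omega^*_{(D[P],P)}$. Let $M_n\subset E_n$ be the subring generated by the image of $W_n\Omega^*_D$, the elements $[\alpha(k)]$, and the forms $d\log k$. These subrings are stable under $R$, $F$ and $d$. We claim that
$$E_n=\sum_s\,(V^sM_{n-s}+dV^sM_{n-s}).$$
By the relations, the right-hand side is stable under $R$, $F$, $V$ and $d$. If $s\le s'$, then $F^{s'}$ maps $V^sM+dV^sM$ into $M$. The projection formula and the Leibniz rule then show that the right-hand side is a ring. It contains the image of $W_n(D[P])$. So it is a log Witt complex, and the claim follows since $E$ is initial.

Thus $E_n$ is spanned by elements $V^s(\omega\lambda[\alpha(k)])$ and $dV^s(\omega\lambda[\alpha(k)])$, where $\omega\in W_{n-s}\Omega^*_D$ and $\lambda$ is a product of forms $d\log$. Such an element maps to degree $w=k/p^s$ for the natural $G$-grading of $\mathrm{TR}^n_*(D[L])$. We may therefore fix $w$.

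Let $u\ge0$ be minimal with $k_0=p^uw\in L$. Then $k_0\in P$ by saturation. The formula
$$V^s(\omega\lambda[\alpha(k)])=V^u(V^{s-u}(\omega)\lambda[\alpha(k_0)])$$
lets us assume that $s=u$. Choose a basis $k_1,\dots,k_r$ of $L$ with $k_0=ck_1$. We may take $\lambda$ to be a product of distinct forms $d\log k_m$.

If $u=0$, the elements $\omega\lambda[\alpha(k_0)]$ already span, since their span is closed under $d$.

If $u>0$, then $p\nmid c$, and we may omit $d\log k_1$. Indeed,
$$c\,\omega\lambda[\alpha(k_0)]\,d\log k_1=\pm\big(d(\omega\lambda[\alpha(k_0)])-d\omega\cdot\lambda[\alpha(k_0)]\big),$$
while $V^ud=p^udV^u$ and $dV^ud=p^u\eta\,dV^u=0$.

We now apply (3.2.1) to the variable given by $k_1$, and then to the remaining variables. In both cases it shows that the coefficients $\omega$ of our spanning set map to distinct direct summands $\mathrm{TR}^{n-u}_*(D)$ of $\mathrm{TR}^n_*(D[L])$. So if a sum of these elements maps to a multiple of $p^v$, then every coefficient is a multiple of $p^v$, by the case $P=0$. ∎

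**3.3.** *Proof of Theorem B(i).* Let $A$ be any $\mathbb Z[P]$-algebra with $\tilde A\in\mathcal Q$. The $\tilde A$-algebra $\Omega^*_{\tilde A}/p^v$ is generated by $dA$ and the forms $d\log y^k$, which have degree zero. Since $\tilde A_0=A$, the complex $W_1\,\omega^*_{(A,P)}$ maps onto its degree zero part. Lemma 1.2.2(ii) and induction on $n$ show that the map of the theorem is surjective.

Suppose that $A=D[P]$ as in Lemma 3.2.2. Consider the ring map $\tilde A\to D[L]$ that sends $x^a$ to $1$ and $y^k$ to $k$. The composite
$$W_n\,\omega^j_{(A,P)}/p^v\to H^j_n(j;\mathbb Z/p^v)\to\mathrm{TR}^n_j(D[L];\mathbb Z/p^v)$$
is injective by that lemma. So the map of the theorem is bijective in this case.

In general, use the resolution $A_\bullet\to A$ from the proof of Lemma 2.2.2. By Lemma 1.2.2(i), $\mathcal W_n(j)(\tilde A)/p^v$ is the realization of $\mathcal W_n(j)(\tilde A_\bullet)/p^v$. Its top cohomology is therefore the coequalizer of the top cohomology groups for $A_1$ and $A_0$.

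The functor $A\mapsto W_n\,\omega^j_{(A,P)}$ also preserves reflexive coequalizers. Indeed, pairs consisting of a $\mathbb Z[P]$-algebra and a log Witt complex over it are defined by finitary operations and equations. Their reflexive coequalizers are thus computed on underlying sets, and the de Rham-Witt complex is left adjoint to the forgetful functor. This completes the proof. ∎

## 4. The pro-system $\mathrm{TR}^\cdot_*(A,P;p,\mathbb Z/p^v)$

**4.1.** *Proof of Theorem B(ii).* It suffices to show that
$$R^N\colon H^j(Q_{n+N}(i)(\tilde A))_0\to H^j(Q_n(i)(\tilde A))_0$$
is zero for $j\le i$. Let $g=x^{h/p^{n+N-1}}$. Then
$$g^{p^{n+N-1}}=x^h=\alpha(h)y^{-h}\in p\tilde A.$$
By Propositions 2.1.2 and 1.3.4, $[g]^2$ annihilates the source.

On the other hand, $g^2=x^\epsilon$ with $p^{n-1}\ell_m(\epsilon)\le2e/p^N<1$. By Lemma 2.2.2, multiplication by $[g]^2$ is injective on the target. Since $R$ commutes with multiplication by $[g]^2$, the map $R^N$ is zero. ∎

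**4.2.** Let $\mathcal O=\mathbb Z_{(p)}[\mu_{p^v}]$. A generator of $\mu_{p^v}$ gives a Bott element $\beta\in H^0(\mathcal W_n(1)(\mathcal O)/p^v)$. By Lemma 1.3.5,
$$H^0(\mathcal W_n(s)(\mathcal O)/p^v)=\pi_{2s}(\mathrm{Fil}^s\mathrm{TR}^n(\mathcal O)/p^v)=\mathrm{TR}^n_{2s}(\mathcal O;\mathbb Z/p^v).$$
So the classes $\beta^s$ define maps $\mu_{p^v}^{\otimes s}\to\mathrm{TR}^n_{2s}(\mathcal O;\mathbb Z/p^v)$ that are compatible with $R$.

The map of Theorem A is the product of these maps with the canonical maps of Section 3.1. This definition needs no multiplication on the Moore spectrum. For $p$ odd it is the map of [15].

*Proof of Theorem A.* Modulo $p$ we have $\beta^{p-1}=v_1$. Consider the maps
$$\beta\colon H^j_\cdot(i;\mathbb Z/p)\to H^j_\cdot(i+1;\mathbb Z/p),\qquad i\ge j.$$
By Theorem B(ii), every composite of $p-1$ consecutive ones is a pro-isomorphism. Hence each of them is a pro-isomorphism.

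Since $H^{i+1}_n(i;\mathbb Z/p)=0$, the cone of $\beta$ from weight $i$ to weight $i+1$ has pro-zero cohomology in degrees $\le i$, in $G$-degree zero. The corresponding cone modulo $p^v$ is an extension of $v$ copies of this one, so it has the same property. Together with Theorem B(i), this shows that
$$W_\cdot\,\omega^j_{(A,P)}\otimes\mu_{p^v}^{\otimes s}\to H^j_\cdot(j+s;\mathbb Z/p^v)$$
is a pro-isomorphism for all $j,s\ge0$.

By construction, this map lifts to $\pi_{j+2s}(\mathrm{Fil}^{j+s}\mathrm{TR}^\cdot(\tilde A)/p^v)_0$. So the spectral sequence degenerates in the category of pro-abelian groups. The filtration is finite in each total degree, and the map of the theorem is a pro-isomorphism on its graded pieces. ∎

**4.3.** Hesselholt and Madsen use a different model for the log theory. Let $A$ be a $p$-torsion free regular ring, and suppose that the radical of $pA$ is generated by an element $\pi$ with $A/\pi$ regular. In [15, §1.5] they construct ring spectra $\mathrm{TR}^n(A|A[1/p])$ and cofibration sequences of $\mathrm{TR}^n(A)$-modules
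$$\mathrm{TR}^n(A/\pi)\to\mathrm{TR}^n(A)\to\mathrm{TR}^n(A|A[1/p])\xrightarrow{\partial}\Sigma\mathrm{TR}^n(A/\pi).$$
They also construct a class $d\log\pi$ with $\partial(d\log\pi)=\pm1$ [15, §2.3]. These constructions do not use that $p$ is odd.

The relation between the two models is studied by Lundemo [20]. We give a direct proof of the statement we need. Let $P=\mathbb N$ and $\alpha(1)=\pi$.

**Proposition 4.3.1.** *There is a map of $\mathrm{TR}^\cdot(A)$-modules*
$$\mathrm{TR}^\cdot(A|A[1/p])\to\mathrm{TR}^\cdot(A,\mathbb N)$$
*that preserves $1$ and $d\log\pi$ and induces a pro-isomorphism of homotopy groups with $\mathbb Z/p^v$-coefficients.*

*Proof.* The ring $\tilde A$ is the union of the regular rings
$$A_r=A[y^{\pm1},x_r]/(x_r^{p^r}y-\pi),$$
and $A_r/x_r=(A/\pi)[y^{\pm1}]$. The base change of an $A_r/x_r$-module to $A_{r+1}$ has a natural filtration whose $p$ quotients are copies of the module. By additivity, the transition maps on the spectra $\mathrm{TR}^n(A_r/x_r)$ are multiplication by $p$. Hence, after completion, the colimit of the spectra $\mathrm{TR}^n(A_r|A_r[1/p])$ is $\mathrm{TR}^n(\tilde A)$.

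We get a map $\mathrm{TR}^n(A|A[1/p])\to\mathrm{TR}^n(\tilde A)$. It takes $d\log\pi$ to $d\log x+d\log y=d\log y$. We compose it with the projection to degree zero.

The cofiber of $\mathbb S[B^{\rm cy}\mathbb N]\to\mathbb S[B^{\rm rep}\mathbb N]$ is $\Sigma\mathbb S$. So $\mathrm{TR}^n(A,\mathbb N)$ sits in a cofibration sequence of the same form, again with $\partial(d\log\pi)=\pm1$ [24].

By [12, Th. B] and Popescu's theorem, $\mathrm{TR}^\cdot_*(A/\pi;\mathbb Z/p^v)$ is pro-isomorphic to $W_\cdot\Omega^*_{A/\pi}/p^v$, which is a quotient of $W_\cdot\Omega^*_A$. Both boundary maps are therefore pro-surjective. So both theories are extensions of $W_\cdot\Omega^{*-1}_{A/\pi}/p^v$ by $\mathrm{TR}^\cdot_*(A;\mathbb Z/p^v)$. Our map is the identity on the subobject and, up to sign, on the quotient. ∎

The complex $W_\cdot\,\omega^*_{(A,\mathbb N)}$ is generated over $W_\cdot\Omega^*_A$ by $1$ and $d\log\pi$. So Theorem A also holds for $\mathrm{TR}^\cdot(A|A[1/p])$, at every prime $p$.

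## 5. Descent from the generic fiber

**5.1.** Let $S$ be a perfectoid ring, possibly with $p$-torsion. Then $\Delta=A_{\rm inf}(S)$, and $\varphi\colon\mathcal N^{\ge i}\{i\}\to\Delta\{i\}$ is bijective for $i\ge0$ [6, §6]. The induction in Lemma 1.3.3(ii) shows that $\mathrm{TR}^n(S)$ is even and that
$$\mathcal T_n(i)(S)=\Delta\{i\}/I_n .$$
The map $R$ is induced by $\varphi^{-1}$ followed by the inclusion.

We use the $p$-complete arc topology of [7, §8]. Perfectoid rings form a basis for it, and on them $\mathcal T_n(i)$ has no higher cohomology. Put
$$Y_n(i)(B)=R\Gamma_{\rm arc}(B,\mathcal T_n(i)).$$
On a quasiregular semiperfectoid ring, this is the value of $\mathcal T_n(i)$ on the perfectoidization. By descent we get a natural map
$$\gamma\colon\mathcal W_n(i)(B)\to Y_n(i)(B)$$
for $B\in\mathcal Q$. It commutes with $R$ and factors through $\hat\Gamma$.

The formula of Section 2.2 for $B[G]$ holds for $Y_n(i)/p^v$, by descent from perfectoid $B$. So the cohomology of $Y_n(i)(\tilde A)/p^v$ is $G$-graded, and $\gamma$ preserves degrees.

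**Lemma 5.1.1.** *For $i\ge1$ and every ring $B$, the map $v_1\colon Y_\cdot(i)(B)/p\to Y_\cdot(i+p-1)(B)/p$ is a pro-isomorphism on cohomology. If $pB=0$, then $R$ is zero on the cohomology of $Y_\cdot(i)(B)/p$.*

*Proof.* On perfectoid rings, $\mathcal T_n(i)/p$ is the cone of a map of line bundles $(I_n\Delta\{i\})/p\to\Delta\{i\}/p$. In weight $i'=i+p-1\ge p$, the transition maps of both line bundles factor through their twists by $\mathcal N^{\ge p}$.

On perfectoid rings, $\tilde\theta\colon\Delta\{i\}/p\to\mathcal N^{\ge p}\{i'\}/p$ is an isomorphism. So we obtain natural maps
$$\rho=\tilde\theta^{-1}\varphi^{-1}\colon\mathcal T_{n+1}(i')/p\to\mathcal T_n(i)/p$$
with $v_1\rho=R$ and $\rho v_1=R$. This proves the first statement. The second follows because $v_1=0$ in characteristic $p$. ∎

**Lemma 5.1.2.** *Let $i\ge1$.*

(i) *If $\alpha(P)\subset A[1/p]^\times$, then $H^*(Y_\cdot(i)(A)/p^v)\to H^*(Y_\cdot(i)(\tilde A)/p^v)_0$ is a pro-isomorphism.*

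(ii) *For a complete discrete valuation ring $\mathcal O_K$ of mixed characteristic, the map $H^*(Y_\cdot(i)(\mathcal O_K)/p^v)\to H^*(G_K,\mathcal T_\cdot(i)(\mathcal O_C)/p^v)$ is a pro-isomorphism.*

*Proof.* We may take $v=1$. By Lemma 5.1.1, we may replace $Y_n(i)(B)/p$ by the fiber $Y'(B)$ of its map to $Y_n(i)(B/p)/p$. The functor $Y'$ satisfies arc descent. By arc excision [7, Cor. 8.12 and its proof], it takes an integral map that is bijective after inverting $p$ to an equivalence.

For (ii), apply this to the maps from $\mathcal O_{\bar K}^{\otimes(m+1)}$, with tensor products taken over $\mathcal O_K$, to the rings of locally constant functions $G_K^m\to\mathcal O_{\bar K}$.

For (i), the degree zero part of $Y'(\tilde A)$ is the totalization of the cobar construction $Y'(\tilde A[G^\bullet])$. So it satisfies arc descent in the $\mathbb Z[P]$-algebra $A$. We may therefore assume that $\alpha$ extends to $P_\infty$. Then
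$$x^a\mapsto\alpha(a)z^a,\qquad y^k\mapsto z^{-k}$$
defines a graded map $\tilde A\to A[G]$. It is integral, since its image contains $A[L]$. It is bijective after inverting $p$, since $\alpha(P)$ then consists of units. Hence $Y'(\tilde A)_0=Y'(A[G])_0=Y'(A)$. ∎

**5.2.** The next result bounds the failure of descent independently of the level.

**Proposition 5.2.1.** *Suppose that $B$ satisfies the Segal condition. For $j\le i$, the kernel and cokernel of*
$$\gamma\colon H^j(\mathcal W_n(i)(B)/p)\to H^j(Y_n(i)(B)/p)$$
*are annihilated by a power of $v_1$ that depends only on $j$.*

*Proof.* Let $E(i)=R\Gamma(B,\Delta\{i\}/p)$, and let $f\colon E(i)\to E(pi)$ be the $p$th power map. Put $E_\infty(i)=\operatorname{colim}_rE(p^ri)$, where $v_1$ acts on the $r$th term by $v_1^{p^r}$.

Let $\nu=(p^n-1)/(p-1)$. The cone of $v_1^\nu$ on $E$ is $\Delta\{i\}/(p,I_n)$. By Lemma 1.3.3(ii), this computes the source of $\gamma$.

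The cone of $v_1^\nu$ on $E_\infty$ is $Y_n(i)/p$. Indeed, the prism of the perfectoidization of $S$ is the completed perfection of the prism of $S$ [7, Cor. 7.3]. Nygaard completion does not affect this, as $\varphi(\mathcal N^{\ge m})\subset I^m$. Moreover, filtered colimits commute with totalizations of coconnective complexes.

So it suffices to bound the kernel and cokernel of $E\to E_\infty$ in cohomological degrees $j$ and $j+1$. Let $H(i)$ be the cohomology of $E(i)$ in one of these degrees, and choose $c$ with $pc\ge j+1$.

Put $i'=i+c(p-1)$. By Lemma 1.3.3(i), $f$ identifies the cohomology of $\mathcal N^{\ge pc}\{i'\}/p$ in this degree with that of
$$I^{pc}\Delta\{pi'\}/p=v_1^{pc}\,\Delta\{pi\}/p,$$
which is $H(pi)$. The inverse, followed by the inclusion, is a map $\psi\colon H(pi)\to H(i')$. Since $v_1^c\in\mathcal N^{\ge pc}$, we have
$$f\psi=v_1^{pc},\qquad\psi f=v_1^c .$$

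We claim that $v_1^{2c}$ annihilates the kernel of $f^r$. Suppose that $f^r(u)=0$. Inductively, $v_1^{2c}f(u)=0$. So $f(v_1^cu)=v_1^{pc}f(u)=0$, and applying $\psi$ gives $v_1^{2c}u=0$.

We also claim that $v_1^{2cp^r}u\in\operatorname{im}f^r$ for every $u\in H(p^ri)$. Inductively, $v_1^{2cp^{r-1}}u=f^{r-1}(u')$ with $u'\in H(pi+2c(p-1))$. The weight of $v_1^{(p-2)c}u'$ is divisible by $p$. Hence $v_1^{(2p-2)c}u'=f(u'')$ for some $u''$, and then $f^r(u'')=v_1^{2cp^r}u$.

Thus $v_1^{2c}$ annihilates both the kernel and the cokernel. ∎

*Proof of Theorem C.* Fix $j$, and for $i\ge\max(j,1)$ consider the map of pro-groups
$$\gamma\colon H^j_\cdot(i;\mathbb Z/p)\to H^j(Y_\cdot(i)(\tilde A)/p)_0 .$$
By Theorem B(ii) and Lemma 5.1.1, multiplication by $v_1$ is a pro-isomorphism on the source and the target. It is therefore a pro-isomorphism on the kernel and the cokernel. By Proposition 5.2.1, it is also nilpotent on these. Hence they are pro-zero.

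Since $H^{i+1}_n(i;\mathbb Z/p)=0$, the cone of $\gamma$ has pro-zero cohomology in degrees $\le i$. This property passes from $\mathbb Z/p$ to $\mathbb Z/p^v$ by extensions. The theorem now follows from Lemma 5.1.2 and Theorem B(i). ∎

**5.3.** *Proof of Theorem D.* Let $k$ be the residue field of $K$, and write $M_n(i)=\mathcal T_n(i)(\mathcal O_C)$. As in Proposition 4.3.1, the third terms of the localization sequences vanish in the colimit over the finite extensions of $K$. So $\mathrm{TR}^n(\mathcal O_{\bar K}|\bar K)\simeq\mathrm{TR}^n(\mathcal O_C)$. Its homotopy group with $\mathbb Q_p/\mathbb Z_p$-coefficients is $M_n(i)\otimes\mathbb Q_p/\mathbb Z_p$ in degree $2i$, and is zero in odd degrees.

We first treat the Galois cohomology. The inertia group has $p$-cohomological dimension at most one [25, II.3.3]. By the additive form of Hilbert's Theorem 90, discrete semilinear torsion $W(\bar k)$-modules have no higher $G_k$-cohomology. Hence $M_n(i)/p$ and $M_n(i)\otimes\mathbb Q_p/\mathbb Z_p$ have no $G_K$-cohomology in degrees $\ge2$. By completeness, the same is true of $M_n(i)$.

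Let $i\ge1$. Then $M_n(i)[1/p]\cong C(i)^n$, and Tate [26] showed that $H^0$ and $H^1$ of $C(i)$ vanish. It follows that $H^1(G_K,M_n(i)\otimes\mathbb Q_p/\mathbb Z_p)=0$, which completes the proof of the vanishing statement. It also follows that $H^0(G_K,M_n(i))=0$ and that
$$(M_n(i)\otimes\mathbb Q_p/\mathbb Z_p)^{G_K}=H^1(G_K,M_n(i)).$$
This group is torsion and derived $p$-complete, so it has bounded exponent [3].

Let $X^n=\mathrm{TR}^n(\mathcal O_K|K)$, and let $Z^n$ be the continuous homotopy fixed point spectrum of $G_K$ acting on $\mathrm{TR}^n(\mathcal O_C)$. Both spectra have torsion free $\pi_0$. In positive degrees, their homotopy groups are zero in even degrees and bounded torsion in odd degrees. For $Z^n$ we have just seen this. For $X^n$ it follows from Lemma 1.3.5 and the localization sequence, since $\mathrm{TR}^n_*(k)$ is a polynomial algebra over $W_n(k)$ on a class of degree two.

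So for $q$ odd, both sides of the map in the theorem vanish. For $q=2i$, the map is $\pi_{2i-1}X^\cdot\to\pi_{2i-1}Z^\cdot$.

We claim that $\pi_q(X^\cdot/p)\to\pi_q(Z^\cdot/p)$ is a pro-isomorphism for $q\ge1$. By Theorem C and the vanishing above, the groups $H^j_\cdot(i;\mathbb Z/p)$ of $(\mathcal O_K,\mathbb N)$ are pro-zero for $j\ge2$. Hence, for $i\ge1$ and $j=0,1$,
$$\mathrm{TR}^\cdot_{2i-j}(\mathcal O_K,\mathbb N;\mathbb Z/p)\cong H^j_\cdot(i;\mathbb Z/p)\cong H^j(G_K,M_\cdot(i)/p)=\pi_{2i-j}(Z^\cdot/p).$$
By the naturality of $\gamma$, the restriction of this isomorphism to $\mathrm{TR}^\cdot_*(\mathcal O_K;\mathbb Z/p)$ is the canonical map. The groups $\mathrm{TR}^\cdot_q(k;\mathbb Z/p)$ are pro-zero for $q>0$. So for $q\ge2$, the group $\mathrm{TR}^\cdot_q(\mathcal O_K;\mathbb Z/p)$ maps pro-isomorphically to both log theories. This proves the claim for $q\ge2$.

For $q=1$, the two groups are the reductions modulo $p$ of $\pi_1X^\cdot$ and $\pi_1Z^\cdot$. Multiplication by $v_1\in\mathrm{TR}^\cdot_{2p-2}(\mathcal O_K;\mathbb Z/p)$ maps them compatibly to the groups in degree $2p-1$. It is a pro-isomorphism on the source by Proposition 4.3.1 and Theorem B(ii), and on the target by Lemmas 5.1.1 and 5.1.2. The claim follows.

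Finally, let $U_n$ be the cone of the map of groups $\pi_{2i-1}X^n\to\pi_{2i-1}Z^n$. By the claim, $U_\cdot/p$ has pro-zero cohomology. Hence $H^*(U_\cdot)/p^a$ is pro-zero for every $a$. Each $H^*(U_n)$ is annihilated by some $p^a$, so the transition maps into it factor through $H^*(U_m)/p^a$. They therefore vanish for $m$ large. ∎
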